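\documentclass{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{mathrsfs,mathtools,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cT}{\mathscr{T}}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclareMathOperator{\tr}{tr}
\newcommand{\argument}{\,\cdot\,}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\;\mathrm{d}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}

\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
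\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{theorem_no_number}{Theorem}

\begin{document}

\title{On Automatic Smoothing and Kernels for Diffusions in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every continuous strong Markov process on a subset of a surface obeys an alternative at each starting point: it initially moves along a fixed arc, or its resolvent maps all bounded Borel functions to functions that are continuous at this point. Continuity refers to a canonical second countable topology, which is the given one for Feller diffusions. No ellipticity, bracket condition or symmetry is assumed. As consequences, we characterize the planar diffusions whose resolvent is a kernel operator, and we prove that a symmetric planar Feller diffusion which is nowhere confined to an arc is strong Feller and has a heat kernel.
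\end{abstract}

\maketitle

\section{Introduction}

The question which linear operators are given by integration against a measurable function has several abstract answers. Bukhvalov \cite{bukhvalov} described these \emph{kernel operators} by a continuity property, and Arendt and Bukhvalov \cite{arendt} applied this description to resolvents and semigroups. More recently, Gerlach and Gl\"uck \cite{gg} proved that a positive operator between $L^p$-spaces has a kernel precisely if it maps positive functions to lower semi-continuous ones for some second countable topology. Thus, having a kernel is the same as being smoothing in a suitable sense.

For a given evolution equation it remains to decide whether it is smoothing, and for which topology. For diffusions on the line this is classical: every regular one has a continuous transition density \cite[Sec~4.11]{ito}. In higher dimensions the standard answers rest on additional structure, such as ellipticity \cite{nash,sv}, smooth vector fields with a bracket condition \cite{hormander}, or self-similarity \cite{barlow}. It has long been observed that less is needed in two dimensions. Serrin \cite{serrin} used the maximum principle and the topology of the plane to prove Harnack's inequality without continuity of the coefficients. Fedi\u{\i} \cite{fedii} found planar operators that are hypoelliptic however fast they degenerate along a line, while Kusuoka and Stroock \cite{ks} showed that their three-dimensional analogues need not be. For rough, infinitely degenerate equations, continuity of solutions is known under Orlicz--Sobolev and Poincar\'e inequalities \cite{krss}.

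\subsection*{Contribution of this article}

We show that in two dimensions no such structure is needed. The only obstruction to smoothing is the evident one, namely that the motion is in fact one-dimensional.

By a \emph{diffusion} we mean any strong Markov process with continuous paths. A point $x$ is an \emph{arc point} if there is a deterministic arc in which the process, started at $x$, almost surely stays for a positive time. The \emph{law topology} is the coarsest topology for which the law of the process depends continuously on the starting point. It is second countable, and it is the given topology if the diffusion is Feller. Details are in Section~\ref{sec:notation}. Our main result is Theorem~\ref{thm:main}, which reads as follows.

\begin{theorem_no_number}
Consider a diffusion on a Borel subset $E$ of a surface, with resolvent $(R_\lambda)_{\lambda>0}$. For every $x\in E$ at least one of the following holds:
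\begin{enumerate}[\upshape (a)]
\item $x$ is an arc point.
\item For every $\lambda>0$ and every bounded Borel function $f$, the function $R_\lambda f$ is continuous at $x$ with respect to the law topology.
\end{enumerate}
In particular, a Feller diffusion without arc points has a strong Feller resolvent.
\end{theorem_no_number}

To the best of our knowledge, no result of this generality was known. The process need not be symmetric or a semimartingale, and the state space may be any planar fractal. If the generator is a differential operator, its principal part may be degenerate everywhere and its coefficients may be merely continuous; see Example~\ref{ex:kinetic}. Unlike the results quoted above, the theorem is purely qualitative and yields no modulus of continuity.

The theorem identifies a topology of the kind asked for in \cite{gg}. It leads to a complete answer to the kernel question for planar resolvents, which we prove as Theorem~\ref{thm:kernel}.

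\begin{theorem_no_number}
Consider a diffusion on a Borel subset $E$ of a surface. Let $\mu$ be a $\sigma$-finite Borel measure on $E$ and assume that $R_\lambda$ induces a bounded operator on $L^p(\mu)$, where $p\in[1,\infty)$. This operator is a kernel operator if and only if there is an at most countable set $D\subseteq E$ which the process hits immediately from $\mu$-almost every arc point.
\end{theorem_no_number}

For symmetric diffusions the smoothing passes from the resolvent to the semigroup (Theorem~\ref{thm:symmetric}). In particular, \emph{a planar Feller diffusion without arc points which is symmetric with respect to a locally finite measure of full support is strong Feller and has transition densities}. These conclusions fail in $\R^3$, even for smooth operators that are elliptic on a dense open set (Example~\ref{ex:three}).

The idea of the proof is the following. If $R_\lambda f$ is discontinuous at $x$, then paths from $x$ are uniform limits of paths in a set which they themselves avoid. In the plane this forces them to run along the boundaries of certain domains. Carath\'eodory's continuity theorem, Moore's triod theorem and Blumenthal's zero-one law then show that they run along one deterministic curve. Finally, the strong Markov property prevents this curve from branching. The topological part of the argument is given in Section~\ref{sec:shadow} and the probabilistic part in Section~\ref{sec:range}.

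\section{Notation and terminology}
\label{sec:notation}

We use basic facts about Markov processes, for which we refer to \cite{bg,sharpe}.

\subsection*{Paths and surfaces}

A \emph{surface} $M$ is a second countable Hausdorff space that is locally homeomorphic to $\CC$. A \emph{path} is a continuous map on an interval, and $\tr\gamma$ denotes the image of a path $\gamma$. A path $\gamma$ \emph{lies initially} in a set $B$ if $\gamma([0,\delta])\subseteq B$ for some $\delta>0$. An \emph{arc} is a homeomorphic image of $[0,1]$, and a \emph{Peano continuum} is a continuous image of $[0,1]$. A \emph{triod} is a union of three arcs which have a common endpoint and are otherwise pairwise disjoint.

\subsection*{Diffusions}

Let $E$ be a Borel subset of a surface $M$. We endow $\Omega\coloneqq C([0,\infty),E)$ with the topology of locally uniform convergence, and we write $X_t$ for the coordinate maps, $\theta_t$ for the shifts and $\cF_t\coloneqq\sigma(X_s:s\le t)$. A \emph{diffusion} on $E$ is a family $(\bP_x)_{x\in E}$ of Borel probability measures on $\Omega$, Borel measurable in $x$, which satisfies $\bP_x(X_0=x)=1$ and the strong Markov property with respect to $(\cF_{t+})$. Absorbing points are allowed. Its semigroup and resolvent are
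\[
T_tf(x)\coloneqq \bE_xf(X_t),\qquad R_\lambda f(x)\coloneqq\int_0^\infty e^{-\lambda t}T_tf(x)\dx t .
\]
The corresponding measures are denoted by $T_t(x,\argument)$ and $R_\lambda(x,\argument)$. The null sets of $R_\lambda(x,\argument)$ do not depend on $\lambda>0$. We need two standard facts.
\begin{enumerate}
\item[(M1)] Every event in $\cF_{0+}$ has $\bP_x$-probability $0$ or $1$ (Blumenthal's law). This applies to the event that the path lies initially in a given closed set.
\item[(M2)] If $f\ge0$ is a bounded Borel function and $u=R_\lambda f$, then $e^{-\lambda t}u(X_t)$ is an almost surely right continuous supermartingale under every $\bP_x$; see \cite[\S 7]{sharpe}.
\end{enumerate}

\begin{definition}
A point $x\in E$ is an \emph{arc point} if there is an arc $A\subseteq M$ such that $\bP_x$-almost every path lies initially in $A$. The \emph{law topology} $\cT$ is the coarsest topology on $E$ for which $x\mapsto\bP_x$ is continuous with respect to weak convergence of measures.
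\end{definition}

The map $x\mapsto\bP_x$ is a Borel injection into a separable metrizable space. Hence $\cT$ is separable and metrizable and consists of Borel sets. It is finer than the given topology, to which all topological terms refer unless $\cT$ is mentioned. We call the diffusion \emph{Feller} if both topologies coincide. This is the case if $E$ is locally compact and $(T_t)$ acts as a $C_0$-semigroup on $C_0(E)$ \cite[Thm~4.2.5]{ek}. It is also the case for well-posed martingale problems with bounded continuous coefficients \cite[Sec~11.1]{sv}. An operator is \emph{strong Feller} if it maps bounded Borel functions to continuous functions.

\subsection*{Kernel operators}

Let $\mu$ be a $\sigma$-finite Borel measure on $E$ and $p\in[1,\infty)$. A positive operator $S$ on $L^p(\mu)$ is a \emph{kernel operator} if $Sf=\int k(\argument,y)f(y)\dx\mu(y)$ for all $f$, with a jointly measurable function $k\ge0$. Suppose that $S$ is induced by a Borel family of finite measures $S(x,\argument)$; this includes that $S(\argument,N)=0$ almost everywhere if $\mu(N)=0$. Since the Borel $\sigma$-algebra is countably generated, $S$ is then a kernel operator if and only if $S(x,\argument)\ll\mu$ for $\mu$-almost all $x$.

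\section{Shadowed Paths in the Plane}
\label{sec:shadow}

This section contains no probability. We study the following notion.

\begin{definition}
Let $Z\subseteq M$. A path $\gamma\colon[0,\delta]\to M$ is \emph{shadowed by $Z$} if $\tr\gamma\cap Z=\emptyset$ and $\gamma$ is a uniform limit of paths $[0,\delta]\to Z$.
\end{definition}

Let $K\subseteq\CC$ be a Peano continuum with more than one point. Its complement in the Riemann sphere has at most countably many components $V_j$, $j\in J$, and these are simply connected. We choose conformal maps $\psi_j$ from the unit disc $\D$ onto $V_j$ and use three classical theorems.
\begin{enumerate}
\item[(T1)] For each $\eps>0$, only finitely many $V_j$ have spherical diameter larger than $\eps$ (Schoenflies; see \cite[\S 61.II]{kuratowski}).
\item[(T2)] Each $\partial V_j$ is locally connected (Torhorst; see \cite[\S 61.II]{kuratowski}). Hence $\psi_j$ extends continuously to $\overline\D$, with $\psi_j(\partial\D)\subseteq K$ (Carath\'eodory; see \cite[Thm~2.1]{pommerenke}).
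\item[(T3)] Every family of pairwise disjoint triods in the sphere is at most countable (Moore \cite{moore}).
\end{enumerate}
We call the maps $\phi_j\colon\R\to K$, $\phi_j(s)\coloneqq\psi_j(e^{is})$, the \emph{boundary curves} of $K$. By the reflection principle, no $\phi_j$ is constant on a non-degenerate interval. The first part of the next lemma is a standard use of Moore's theorem; compare \cite[Ch~2]{pommerenke}.

\begin{lemma}
\label{lem:lift}
In this situation the following hold.
\begin{enumerate}[\upshape (a)]
\item For all but countably many $z\in K$ there are at most two pairs $(j,\zeta)\in J\times\partial\D$ with $\psi_j(\zeta)=z$.
\item If a non-constant path $\gamma\colon[0,\delta]\to K$ is a uniform limit of paths in $\CC\setminus K$, then $\gamma=\phi_j\circ g$ for some $j\in J$ and some continuous $g\colon[0,\delta]\to\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If there are three such pairs, the corresponding arcs $\psi_j([\frac12,1]\zeta)$ form a triod which meets $K$ only in $z$. Triods obtained from different points $z$ are disjoint, so (T3) applies.

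(b) Let $\eta_n\to\gamma$ uniformly, where the $\eta_n$ are paths in $\CC\setminus K$. Each $\eta_n$ runs in a single component. By (T1) we may pass to a subsequence for which this is always the same component $V_j$.

We claim that the paths $\xi_n\coloneqq\psi_j^{-1}\circ\eta_n$ are equicontinuous. Otherwise there are $\eps>0$, indices $n_k$ and compact intervals $I_k$ with lengths tending to $0$ such that each $\xi_{n_k}(I_k)$ has diameter at least $\eps$. A subsequence of these sets converges in the Hausdorff metric to a continuum $L\subseteq\overline\D$ with more than one point. As the $\eta_n$ are equicontinuous, $\psi_j$ is constant on $L$. But $\psi_j$ is injective on $\D$, and $\psi_j(\D)$ is disjoint from $\psi_j(\partial\D)$. So $L\subseteq\partial\D$, and $\phi_j$ is constant on an interval, which is impossible.

By the Arzel\`a--Ascoli theorem, a subsequence of $(\xi_n)$ converges to a path $\xi$ with $\psi_j\circ\xi=\gamma$. Since $\gamma$ runs in $K$, the path $\xi$ runs in $\partial\D$ and can thus be written as $e^{ig}$ with continuous $g$.
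\end{proof}

It follows that a shadowed path has very few shadowed continuations.

\begin{lemma}
\label{lem:five}
Let $\gamma_1,\dots,\gamma_5\colon[0,\delta]\to\CC$ be shadowed by the same set $Z\subseteq\CC$. Assume that they coincide on an interval $[0,s]$ on which they are not constant. Then one of the sets $\tr\gamma_k$ is contained in the union of the other four.
\end{lemma}

\begin{proof}
The set $K\coloneqq\bigcup_k\tr\gamma_k$ is a Peano continuum disjoint from $Z$. So Lemma~\ref{lem:lift}(b) gives $\gamma_k=\phi_{j_k}\circ g_k$ for each $k$. As $\gamma_1([0,s])$ is uncountable, Lemma~\ref{lem:lift}(a) yields a time $t\in[0,s]$ at which the five pairs $(j_k,e^{ig_k(t)})$ take at most two values. Hence three of these pairs agree. After adding multiples of $2\pi$ to the $g_k$, the three corresponding intervals $g_k([0,\delta])$ have a common point. One of them is then contained in the union of the other two, and we apply the common boundary curve to this inclusion.
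\end{proof}

\section{The Range of the Resolvent}
\label{sec:range}

From now on, $(\bP_x)$ is a diffusion on a Borel subset $E$ of a surface $M$. We first show that a diffusion which runs along a fixed curve, however wild, runs along an arc. A subset of $\Omega$ is called \emph{null} if it is contained in a Borel set of $\bP_x$-measure zero; a non-null set need not be measurable.

\begin{proposition}
\label{prop:curve}
Let $x\in E$ and $\delta>0$, and let $\phi\colon\R\to M$ be continuous and not constant on any non-degenerate interval. Assume that the set
\[
\Omega_0\coloneqq\{\omega\in\Omega : \omega|_{[0,\delta]}=\phi\circ g\text{ for some continuous }g\colon[0,\delta]\to\R\}
\]
is not null with respect to $\bP_x$. Then $x$ is an arc point.
\end{proposition}

\begin{proof}
If the path is initially constant with positive probability, the claim follows from (M1). So we may discard from $\Omega_0$ all paths that are initially constant or do not start at $x$. For each $\omega\in\Omega_0$ we fix a function $g_\omega$ as above.

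For distinct rational numbers $p,q$, let $\Omega_{p,q}$ be the set of all $\omega\in\Omega_0$ for which there are times $t<t'$ with $g_\omega(t)=p$ and $g_\omega(t')=q$. Let $\Omega_1$ arise from $\Omega_0$ by removing those sets $\Omega_{p,q}$ that are null. Then $\Omega_1$ is not null.

\emph{Step 1: Two consequences of the strong Markov property.}
Let $F\subseteq M$ be closed, $\tau\coloneqq\inf\{t>0:X_t\notin F\}$ and $\eps>0$. Assume that $\Omega_{p,q}$ is not null. We claim:
\begin{enumerate}[(a)]
\item If $p<c<q$, if $\phi([c-\eps,c])\subseteq F$, and if $\phi([c,c+\eps'])\not\subseteq F$ for all $\eps'>0$, then $\bP_{\phi(c)}(\tau=0)=1$.
\item If $s$ lies strictly between $p$ and $q$ and $\phi([s-\eps,s+\eps])\subseteq F$, then $\bP_{\phi(s)}(\tau=0)=0$.
\end{enumerate}
Let $\omega\in\Omega_{p,q}$, with times $t<t'$ as above.

For (a), put $\rho\coloneqq\inf\{v>t:g_\omega(v)>c\}\in(t,t')$. There is a rational $r\in(t,\rho)$ with $g_\omega([r,\rho])\subseteq[c-\eps,c]$. So $\omega$ stays in $F$ during $[r,\rho]$ and $\omega(\rho)=\phi(c)$. By the intermediate value theorem, $\omega$ leaves $F$ immediately after $\rho$. With the stopping times $\tau_r\coloneqq r+\tau\circ\theta_r$, the set $\Omega_{p,q}$ is therefore covered by the countably many events
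\[
\{\tau_r<\infty,\ X_{\tau_r}=\phi(c),\ \tau\circ\theta_{\tau_r}=0\}.
\]
One of them has positive probability. The strong Markov property gives $\bP_{\phi(c)}(\tau=0)>0$, and (M1) yields (a).

For (b), choose $\rho\in(t,t')$ with $g_\omega(\rho)=s$, and rational numbers $r<\rho<r'$ in $(t,t')$ with $g_\omega([r,r'])\subseteq[s-\eps,s+\eps]$. The stopping time $S_r\coloneqq\inf\{v\ge r:X_v=\phi(s)\}$ satisfies $S_r(\omega)\le\rho$, and $\omega$ stays in $F$ during $[S_r(\omega),r']$. Thus one of the events $\{S_r<\infty,\ \tau\circ\theta_{S_r}>0\}$ has positive probability, and we conclude as before.

\emph{Step 2: A restriction on double points.}
Fix $\omega\in\Omega_1$. Put $s_0\coloneqq g_\omega(0)$, so that $\phi(s_0)=x$, and let $[m_-,m_+]$ be the range of $g_\omega$. Each point of $(m_-,m_+)\setminus\{s_0\}$ lies strictly between rational numbers $p,q$ with $\omega\in\Omega_{p,q}$, and this set is not null by the definition of $\Omega_1$. For points of $(s_0,m_+)$ we can choose $p<q$.

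Now let $c\in(s_0,m_+)$ and $s\in(m_-,m_+)\setminus\{s_0\}$ satisfy $\phi(c)=\phi(s)$. The conclusions of (a) and (b) exclude each other. Hence, for each $\eps>0$ there is $\eps'>0$ such that
\begin{equation}
\label{eq:double}
\phi([c,c+\eps'])\subseteq\phi([c-\eps,c])\cup\phi([s-\eps,s+\eps]);
\end{equation}
otherwise both (a) and (b) would apply, with $F$ the right hand side.

\emph{Step 3: If $m_+>s_0$, then $\phi$ is injective on $[s_0,s_0+\eta]$ for some $\eta>0$.}
Assume the contrary. We choose $d\in(s_0,m_+)$ with $\phi(d)\ne x$, and points $s_0<s_1<s_2$ with $\phi(s_1)=\phi(s_2)$, as follows. If $\phi^{-1}(x)$ accumulates at $s_0$ from the right, we take $s_1,s_2\in\phi^{-1}(x)$. If not, we take $d$ such that $\phi$ omits $x$ on $(s_0,d]$, and $s_1,s_2$ exist by assumption. In both cases $s_2$ can be taken so close to $s_0$ that $F\coloneqq\phi([s_0,s_2])$ does not contain $\phi(d)$.

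Let $c\in[s_2,d)$ be maximal with $\phi([s_0,c])=F$. Then $\phi(c)=\phi(s)$ for some $s\in[s_0,s_2]$. If $s=s_2$, we may replace $s$ with $s_1$. The same holds if $s=s_0$, since this can only happen in the first case. So we may assume that $s_0<s<c$. For small $\eps$, the right hand side of \eqref{eq:double} is contained in $F$. This contradicts the maximality of $c$.

By reversing the parameter we also see that $\phi$ is injective on some interval $[s_0-\eta,s_0]$ if $m_-<s_0$.

\emph{Step 4: If $m_-<s_0<m_+$, then $\phi$ maps a neighbourhood of $s_0$ into an arc.}
Choose $\eta>0$ with $[s_0-\eta,s_0+\eta]\subseteq(m_-,m_+)$ such that $\phi$ is injective on both halves of this interval. Let $A\coloneqq\phi([s_0-\eta,s_0])$. Choose $\eta'\in(0,\eta)$ with $\phi(s_0-\eta)\notin\phi([s_0,s_0+\eta'])$, and consider the relatively closed subset
\[
C\coloneqq\{c\in(s_0,s_0+\eta'):\phi(c)\in A\}
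\]
of $(s_0,s_0+\eta')$. If $c\in C$, then $\phi(c)=\phi(s)$ for some $s\in(s_0-\eta,s_0)$. By \eqref{eq:double} and the injectivity of $\phi$ on $[s_0,s_0+\eta]$, the set $C$ contains a right neighbourhood of $c$. Consequently, $C$ contains $[c,s_0+\eta')$ for every $c\in C$.

If $C$ accumulates at $s_0$, it follows that $\phi([s_0-\eta,s_0+\eta'])=A$. Otherwise, for small $\eta''>0$ the arc $\phi([s_0,s_0+\eta''])$ meets $A$ only in the common endpoint $x$, and the union of both is an arc.

\emph{Step 5: Conclusion.}
As $m_-<m_+$, Step~3 shows that $s_0$ is isolated in $\phi^{-1}(x)$ from at least one side. Only countably many points of $\phi^{-1}(x)$ have this property. By Steps~3 and~4, $\omega$ lies initially in an arc of the form $\phi([s_0-a,s_0+b])$ with rational $a,b\ge0$. Hence there is a countable family of arcs, independent of $\omega$, such that every $\omega\in\Omega_1$ lies initially in one of them. For one of these arcs this happens with positive probability, and thus almost surely by (M1).
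\end{proof}

The next proposition is the only place where we use that $M$ is a surface. If $Z$ is a Borel set, the paths that meet $Z$ form an analytic subset of $C([0,\delta],M)$. So the set of paths shadowed by $Z$ is universally measurable.

\begin{proposition}
\label{prop:shadow}
Let $x\in E$, let $\delta>0$ and let $Z\subseteq M$ be a Borel set. If $X|_{[0,\delta]}$ is shadowed by $Z$ with positive $\bP_x$-probability, then $x$ is an arc point.
\end{proposition}

\begin{proof}
By (M1) we may assume that almost no path is initially constant. Let $\nu$ be the law of $X|_{[0,\delta]}$ on the Polish space $C([0,\delta],M)$. By inner regularity there is a compact set $\cK$ with $\nu(\cK)>0$ whose elements start at $x$, are shadowed by $Z$ and are not initially constant. As $\cK$ is equicontinuous, we may decrease $\delta$ and assume that all these paths run in an open neighbourhood of $x$, which we identify with $\CC$. They are then shadowed by $Z\cap\CC$. Finally, we replace $\cK$ with the support of $\nu|_{\cK}$.

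We claim that among any five paths in $\cK$ there is one whose image is covered by the images of the others. The $5$-tuples that violate this condition form an open subset of $\cK^5$. If this set is not empty, it contains a product $\cK_1\times\dots\times\cK_5$ of compact sets of positive measure. Consider the events
\[
B_{k,s}\coloneqq\{\omega\in\Omega:\omega\text{ agrees on }[0,s]\text{ with an element of }\cK_k\}\in\cF_s
\]
for $0<s\le\delta$. They increase as $s\downarrow0$, so $B_k\coloneqq\bigcup_sB_{k,s}$ belongs to $\cF_{0+}$. Since $\bP_x(B_k)\ge\nu(\cK_k)>0$, it follows from (M1) that $\bP_x(B_k)=1$. Hence $B_1,\dots,B_5$ have a common element. This yields paths $\gamma_k\in\cK_k$ that coincide on an interval $[0,s]$, in contradiction to Lemma~\ref{lem:five}. The claim is proved.

By symmetry, the closed set of all tuples in $\cK^5$ with $\tr\gamma_5\subseteq\tr\gamma_1\cup\dots\cup\tr\gamma_4$ has positive measure with respect to $\nu^{\otimes5}$. By Fubini's theorem we can fix $\gamma_1,\dots,\gamma_4\in\cK$ such that the Peano continuum $K\coloneqq\tr\gamma_1\cup\dots\cup\tr\gamma_4$ satisfies
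\[
\nu\{\gamma\in\cK:\tr\gamma\subseteq K\}>0 .
\]
Since $K\cap Z=\emptyset$, Lemma~\ref{lem:lift}(b) applies to every path in this set. As $K$ has at most countably many boundary curves, one of them satisfies the assumption of Proposition~\ref{prop:curve}.
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{thm:main}
Assume that $x\in E$ is not an arc point and let $\lambda>0$. Then $R_\lambda f$ is $\cT$-continuous at $x$ for every bounded Borel function $f$, and it is $\cT$-lower semi-continuous at $x$ for every Borel function $f\ge0$.
\end{theorem}

\begin{proof}
Let $0\le f\le1$ and $u\coloneqq R_\lambda f$. It suffices to show that $u$ is $\cT$-lower semi-continuous at $x$. Indeed, upper semi-continuity then follows by considering $1-f$, and the second assertion follows by monotone convergence.

We may assume that $u(x)>0$. Let $0<a<u(x)$ and $Z\coloneqq\{y\in E:u(y)\le a\}$. For $\delta>0$, let $\cC_\delta$ be the closure in $C([0,\delta],M)$ of the set of paths with values in $Z$. We claim that
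\begin{equation}
\label{eq:null}
\bP_x\big(X|_{[0,\delta]}\in\cC_\delta\big)=0\qquad\text{for all }\delta>0 .
\end{equation}
By (M2), $\bP_x$-almost every path lies initially in $E\setminus Z$. Moreover, restriction maps $\cC_\delta$ into $\cC_{\delta'}$ for $\delta'<\delta$. So if \eqref{eq:null} fails, then $X|_{[0,\delta']}$ is shadowed by $Z$ with positive probability for small $\delta'$. This is excluded by Proposition~\ref{prop:shadow}.

Now let $x_n\to x$ with respect to $\cT$. Since $\cC_\delta$ is closed, \eqref{eq:null} and the portmanteau theorem imply that $\bP_{x_n}(X|_{[0,\delta]}\in\cC_\delta)\to0$. A path outside $\cC_\delta$ visits the set $\{u>a\}$. Hence the maximal inequality for the supermartingale in (M2) gives
\[
u(x_n)\ge ae^{-\lambda\delta}\,\bP_{x_n}\Big(\sup_{t\le\delta}u(X_t)>a\Big)\longrightarrow ae^{-\lambda\delta}.
\]
Letting $\delta\downarrow0$ and $a\uparrow u(x)$, we obtain $\liminf_nu(x_n)\ge u(x)$.
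\end{proof}

The usual consequences of the strong Feller property thus hold automatically.

\begin{corollary}
Assume that the diffusion is Feller.
\begin{enumerate}[\upshape (a)]
\item The supports of two distinct ergodic invariant probability measures can only meet in arc points.
\item If there are no arc points, then each $R_\lambda$ is strong Feller. If in addition $E$ is compact, then each $R_\lambda$ is a compact operator on $C(E)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) There is a Borel set $B$ of full measure for the first and of measure zero for the second measure. By invariance, $R_1\one_B$ equals $1$ on a dense subset of the first support and $0$ on a dense subset of the second. So it is discontinuous at every common point.

(b) The first claim is immediate from Theorem~\ref{thm:main}. A product of two strong Feller kernels is continuous in total variation \cite[Ch~1, \S5]{revuz}, so $R_nR_\lambda$ is compact if $E$ is. By the resolvent equation, $\norm{nR_nR_\lambda-R_\lambda}\le2/n$.
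\end{proof}

\section{Characterization of Resolvents with a Kernel}

If there are no arc points, Theorem~\ref{thm:main} verifies the criterion of Gerlach and Gl\"uck \cite{gg} with the law topology. In general, the existence of a kernel is decided at the arc points alone. For an at most countable set $D\subseteq E$ we put $\sigma_D\coloneqq\inf\{t>0:X_t\in D\}$, and we say that $D$ is \emph{hit immediately from $x$} if $\bP_x(\sigma_D=0)=1$.

The following construction of a reference measure from a dense sequence is classical; compare \cite[Sec~V.1]{bg}.

\begin{proposition}
\label{prop:reference}
Let $D\subseteq E$ be at most countable. There is a probability measure $m$ on $E$ such that $R_\lambda(x,\argument)\ll m$ whenever $x$ is not an arc point or $D$ is hit immediately from $x$.
\end{proposition}

\begin{proof}
Let $(d_n)_{n\ge1}$ be a $\cT$-dense sequence that contains all points of $D$, and put $m\coloneqq\sum_n2^{-n}R_1(d_n,\argument)$. If $m(N)=0$, then $u\coloneqq R_1\one_N$ vanishes at every $d_n$. It follows that $u(x)=0$, by Theorem~\ref{thm:main} in the first case and by (M2) in the second.
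\end{proof}

In particular, every planar diffusion without arc points has a reference measure, that is, it satisfies Meyer's hypothesis (L).

\begin{theorem}
\label{thm:kernel}
Let $\mu$ be a $\sigma$-finite Borel measure on $E$, let $p\in[1,\infty)$ and $\lambda>0$, and assume that $R_\lambda$ induces a bounded operator on $L^p(\mu)$. Then the following are equivalent:
\begin{enumerate}[\upshape (i)]
\item $R_\lambda$ is a kernel operator on $L^p(\mu)$.
\item There is an at most countable set $D\subseteq E$ that is hit immediately from every arc point outside a $\mu$-null set.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) $\Rightarrow$ (ii): For at most countable $D$ consider the Borel function $h_D(y)\coloneqq\bE_ye^{-\sigma_D}$. Since $t+\sigma_D\circ\theta_t\downarrow\sigma_D$ as $t\downarrow0$, we have $e^{-t}T_th_D\uparrow h_D$, and hence $nR_{n+1}h_D\to h_D$ pointwise. The essential supremum of the functions $h_{\{d\}}$, $d\in E$, is the supremum of countably many of them. So there is an at most countable set $D$ such that, for each $d\in E$, we have $h_{\{d\}}\le h_D$ almost everywhere.

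By (i), almost every $x$ satisfies $R_\lambda(x,\argument)\ll\mu$. For such $x$ and all $d\in E$,
\[
h_{\{d\}}(x)=\lim_nnR_{n+1}h_{\{d\}}(x)\le\lim_nnR_{n+1}h_D(x)=h_D(x).
\]
It remains to show that $\sup_dh_{\{d\}}(x)=1$ if $x$ is an arc point, say with arc $A$. If the path is almost surely initially constant, take $d=x$. Otherwise, by (M1), one of the at most two components of $A\setminus\{x\}$ is almost surely visited at arbitrarily small times. Then $\sigma_{\{d\}}\to0$ almost surely as $d\to x$ within this component.

(ii) $\Rightarrow$ (i): Let $m$ be as in Proposition~\ref{prop:reference}, so that $R_\lambda(x,\argument)\ll m$ for almost all $x$. Let $N$ be a $\mu$-null set that carries the $\mu$-singular part of $m$. Then $R_\lambda(x,N)=0$ for almost all $x$, and thus $R_\lambda(x,\argument)\ll\mu$ for almost all $x$.
\end{proof}

\section{Heat Kernels of Symmetric Diffusions}

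In this section $\mu$ is a locally finite Borel measure on $E$, and the diffusion is \emph{$\mu$-symmetric}: $\int gT_tf\dx\mu=\int fT_tg\dx\mu$ for all $t>0$ and all Borel functions $f,g\ge0$. Then $(T_t)$ induces a $C_0$-semigroup of self-adjoint contractions on $L^2(\mu)$.

Fukushima showed that, in the symmetric case, absolute continuity passes from the resolvent to the semigroup; see \cite[Thm~4.2.4]{fot}. Sufficient conditions for the same passage for the strong Feller property are given in \cite{kkm}. We need a version at a single point and prove it directly. The last step is an approximation argument of the kind used in \cite{sw}.

\begin{theorem}
\label{thm:symmetric}
Assume that $x\in E$ is not an arc point and that all $\cT$-open sets containing $x$ have positive measure. Let $t>0$. Then $T_t(x,\argument)\ll\mu$, and $T_tf$ is $\cT$-continuous at $x$ for every bounded Borel function $f$.
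\end{theorem}

\begin{proof}
If $\mu(N)=0$, then $R_1\one_N$ vanishes almost everywhere and is $\cT$-continuous at $x$, so it vanishes at $x$. Thus $R_1(x,\argument)\ll\mu$.

For an open set $O\subseteq E$ of finite measure we define
\[
g_O(y)\coloneqq\sup_{t/2<s<t}T_s\one_O(y)\in[0,1].
\]
By Fatou's lemma, $s\mapsto T_s\one_O(y)$ is lower semi-continuous, so it suffices to take the supremum over rational $s$. Hence $g_O$ is a Borel function, and almost everywhere
\[
g_O\le T_t\one_O+\int_{t/2}^t\abs[\Big]{\frac{\mathrm d}{\mathrm ds}T_s\one_O}\dx s ,
\]
where the derivative and the integral are taken in $L^2(\mu)$. The spectral theorem gives $\norm{\frac{\mathrm d}{\mathrm ds}T_s}\le1/s$, and therefore $\norm{g_O}_2\le2\mu(O)^{1/2}$. Since $R_1(x,\argument)\ll\mu$, it follows that $R_1g_O(x)\to0$ as $\mu(O)\to0$.

For $0<r<t/2$ we have $T_t\one_O=T_rT_{t-r}\one_O\le T_rg_O$ everywhere. Averaging over $r$ yields
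\[
T_t\one_O\le\tfrac2te^{t/2}R_1g_O ,
\]
and the right hand side is $\cT$-continuous at $x$ by Theorem~\ref{thm:main}. So for every $\eps>0$ there is $\kappa>0$ with the following property: if $O$ is open and $\mu(O)<\kappa$, then $T_t\one_O<\eps$ on a $\cT$-neighbourhood of $x$. As $\mu$ is outer regular, this implies that $T_t(x,\argument)\ll\mu$.

Finally, let $\abs f\le1$. By the theorems of Lusin and Tietze, there is a continuous function $\tilde f$ with $\abs{\tilde f}\le1$ that agrees with $f$ outside an open set $O$ with $\mu(O)<\kappa$. The function $T_t\tilde f$ is $\cT$-continuous by the definition of $\cT$, and $\abs{T_tf-T_t\tilde f}\le2T_t\one_O<2\eps$ on a $\cT$-neighbourhood of $x$. As $\eps$ was arbitrary, $T_tf$ is $\cT$-continuous at $x$.
\end{proof}

Since $\cT$ is second countable, the union of all $\cT$-open null sets is a null set. It is empty if the diffusion is Feller and $\mu$ has full support. So we obtain the following.

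\begin{corollary}
\label{cor:heat}
\begin{enumerate}[\upshape (a)]
\item If the arc points are contained in a $\mu$-null set, then $T_t$ is a kernel operator on $L^2(\mu)$ for every $t>0$.
\item If the diffusion is Feller and has no arc points, and if $\mu$ has full support, then $T_t$ is strong Feller and $T_t(x,\argument)\ll\mu$ for all $t>0$ and $x\in E$.
\end{enumerate}
\end{corollary}

\section{Examples and Limitations}

We first determine the arc points for a class of everywhere degenerate operators whose coefficients are too rough to form any Lie bracket.

\begin{example}
\label{ex:kinetic}
Let $b\colon\R^2\to\R$ be bounded and continuous, and assume that the martingale problem for
\[
\tfrac12\partial_v^2+b(v,y)\partial_y
\]
is well-posed. This holds, for instance, if $b$ is Lipschitz in $y$, uniformly in $v$. The solution $X=(V,Y)$ is a Feller diffusion, where $V$ is a Brownian motion and $\dot Y=b(X)$. We claim that $(v,y)$ is an arc point if and only if $b(\argument,y)$ vanishes on a neighbourhood of $v$. At all other points, $R_\lambda f$ is therefore continuous for every bounded Borel function $f$.

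If $b(\argument,y)$ vanishes near $v$, then by uniqueness the process initially moves horizontally. Conversely, suppose that $(v,y)$ is an arc point with arc $A$ and that $b(\argument,y)$ vanishes on no neighbourhood of $v$. Since $V$ immediately covers a neighbourhood of $v$, we almost surely have $b(X_q)\ne0$ for arbitrarily small rational $q$. By the Markov property and (M1), there is an arc point $z=(v',y')$, with the same arc, such that $b(z)\neq0$, say $b(z)>0$.

Under $\bP_z$ the component $Y$ is initially strictly increasing. So the path initially runs monotonically along one component of $A\setminus\{z\}$, and this component is deterministic by (M1). Let $\rho_\eps$ be the first time at which $Y=y'+\eps$. It follows that $V_{\rho_\eps}$ equals a deterministic number with probability tending to $1$ as $\eps\downarrow0$. On the other hand, $\rho_\eps/\eps\to1/b(z)$ almost surely. Hence $(V_{\rho_\eps}-v')/\sqrt\eps$ converges in law to a non-degenerate normal distribution, a contradiction.
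\end{example}

Arc points have to be excluded in Theorem~\ref{thm:main}, as Brownian motion along the horizontal lines of $\R^2$ shows. They need not be points of discontinuity, though: for Brownian motion on $E=\R\times\{0\}$ every point is an arc point. Symmetry cannot be omitted in Corollary~\ref{cor:heat}. Indeed, for $b=1$ the process in Example~\ref{ex:kinetic} has no arc points, but each measure $T_t(x,\argument)$ is carried by a line.

Our last example shows that the results are specific to surfaces.

\begin{example}
\label{ex:three}
(a) Let $E$ be the product of a triod with $[0,1]$, a two-dimensional polyhedron. Let the first coordinate perform Brownian motion on the triod while the second stays fixed. This is a Feller diffusion, and from points over the branch point it is not confined to an arc. Yet $\lambda R_\lambda$ fixes every bounded Borel function of the second coordinate.

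(b) Since planar Brownian motion does not hit points, there is a dense open set $W\subseteq\R^2$ which Brownian motion from the origin avoids up to time $1$ with positive probability: take a union of sufficiently small discs around a dense sequence in $\R^2\setminus\{0\}$. Let $a\ge0$ be smooth and bounded with bounded derivatives and $\{a>0\}=W$. The operator
\[
\tfrac12\big(\partial_1^2+\partial_2^2+a(x_1,x_2)^2\partial_3^2\big)
\]
generates a Feller diffusion on $\R^3$ that is symmetric with respect to Lebesgue measure. It is elliptic on a dense open set, and the process is nowhere confined to an arc. But for the plane $H=\{x_3=0\}$ we have $R_\lambda\one_H(0)>0$, while $R_\lambda\one_H=0$ almost everywhere. So $R_\lambda$ is not strong Feller, and $R_\lambda(0,\argument)$ is not absolutely continuous.
\end{example}

\end{document}
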